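\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Dom}{\operatorname{Dom}}

\begin{document}

\title{Theta divisors and the overcompleteness of von Neumann lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Perelomov proved in 1971 that the coherent states over a von Neumann lattice in the plane stay complete when one state is removed, but not when two are. He remarked that his results extend directly to $n$ degrees of freedom.

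We determine what happens for every $n$. The answer depends on the principally polarized abelian variety defined by the lattice. If it is a product of elliptic curves, the least number of states whose removal destroys completeness is $2^n$. In all other cases every finite set of states can be removed. We compute the corresponding number in each Fock space $\F^p$, $0<p\le\infty$, and give an exact criterion for all symplectically rational lattices when $p=2$. For an arbitrary complete lattice, we show that all the states on a complex hyperplane can be removed.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and the main result}
\quad\par

For $0<p\le\infty$, the \emph{Fock space} $\F^p$ consists of the entire functions $f$ on $\C^n$ for which $f^\flat(z):=f(z)e^{-\pi|z|^2/2}$ lies in $L^p(\C^n)$. The Hilbert space $\F^2$ contains the \emph{coherent states}
$$k_a(z)=e^{\pi z\cdot\bar a-\pi|a|^2/2},\qquad a\in\C^n,$$
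which satisfy $\langle f,k_a\rangle=f^\flat(a)$. A set $E\subset\C^n$ is a \emph{uniqueness set} for $\F^p$ if no nonzero $f\in\F^p$ vanishes on $E$. For $p=2$ this means that $\{k_a\}_{a\in E}$ spans a dense subspace, and we then call $E$ \emph{complete}. We measure the overcompleteness of a lattice $\Lambda\subset\C^n$ by its \emph{removal number}
$$r_p(\Lambda):=\inf\{\,|S| : S\subset\Lambda\text{ is finite and }\Lambda\setminus S\text{ is not a uniqueness set for }\F^p\,\},$$
with $\inf\emptyset=\infty$.

The classical case is that of a \emph{von Neumann lattice} \cite{vN}: a lattice of covolume $1$ on which the symplectic form $\omega(a,b)=\operatorname{Im}(a\cdot\bar b)$ is integral. For $n=1$ its completeness was proved by Bargmann--Butera--Girardello--Klauder \cite{BBGK} and by Perelomov \cite{Per71}. Perelomov showed more precisely that $r_2(\Lambda)$ equals $0$, $2$ or $\infty$ according as $\covol(\Lambda)>1$, $=1$ or $<1$. His argument also applies to the other exponents; see Zhu \cite{Zhu}.

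A footnote in \cite{Per71} states that all results of that paper generalize directly to several degrees of freedom. The completeness of a von Neumann lattice does, and its relation to theta functions was developed in \cite{Per72}. The removal statement, however, is proved by dividing by the Weierstrass $\sigma$-function, and there is no such division when $n\ge2$. Later work on Gaussian lattice systems in several variables has mostly concerned the frame property \cite{GL,LW}, which always fails at covolume $1$ (see \cite{CP} for the general classification). The results on complete and minimal systems in \cite{DJ,GHR,NO} concern one degree of freedom. To our knowledge, the removal number of a general von Neumann lattice has not been determined for any $n\ge2$.

In this paper we determine it for all $n$ and $p$. If $\Lambda$ is a von Neumann lattice, then $(\C^n/\Lambda,\omega)$ is a principally polarized abelian variety, and every such variety arises in this way. It is a product of indecomposable principally polarized factors. Let $m(\Lambda)$ be the \emph{largest dimension of a factor}, so that $m(\Lambda)=1$ exactly for a polarized product of elliptic curves.

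\begin{theorem}\label{thm:main}
Let $\Lambda\subset\C^n$ be a von Neumann lattice and let $m=m(\Lambda)$. Then $r_\infty(\Lambda)=0$, and for $0<p<\infty$,
$$
r_p(\Lambda)=
\begin{cases}
(\lfloor 2/p\rfloor+1)^n & \text{if } p\le2 \text{ and } m=1,\\
\infty & \text{if } p\le2 \text{ and } m\ge2,\\
1 & \text{if } p>2 \text{ and } (m-1)p\le 2m,\\
0 & \text{if } (m-1)p>2m.
\end{cases}
$$
In particular, $r_2(\Lambda)=2^n$ for a product of elliptic curves, and every other von Neumann lattice stays complete after the removal of any finite set.
\end{theorem}

Thus Perelomov's two-state theorem fails for every von Neumann lattice with $n\ge2$, and the standard lattice $\Z[i]^n$ is exceptional even in having a finite $r_2$. We also obtain results for more general lattices, which we describe next.

\subsection{Removing a hyperplane}
\quad\par

A point of $\C$ is a complex hyperplane. Read in this way, the one-state half of Perelomov's theorem holds in every dimension, with no arithmetic assumption.

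\begin{theorem}[= Theorem \ref{thm:hyperplane}]
Let $\Lambda\subset\C^n$ be any complete lattice.
\begin{enumerate}
\item For every complex affine hyperplane $\Pi$, the set $\Lambda\setminus\Pi$ is complete.
\item If $n\ge2$ and $S$ is finite, the system $\{k_\lambda\}_{\lambda\in\Lambda\setminus S}$ is not minimal.
\item If $\covol(\Lambda)\ne1$, then $r_2(\Lambda)=\infty$.
\end{enumerate}
\end{theorem}

Here \emph{minimal} means that no member lies in the closed span of the others. The main step is an energy bound for a regularized inverse of the sampling operator, uniform in the regularization. It is a version of the Chern--Weil degree formula for holomorphic subbundles (cf.\ \cite{UY}), taken with respect to Connes' connection on a Heisenberg module \cite{Con}. The commutator behind it is the one in Battle's proof of the Balian--Low theorem \cite{Bat}.

\subsection{The theta divisor of a rational lattice}
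\quad\par

Call $\Lambda$ \emph{rational} if $\omega(\Lambda,\Lambda)\subset\Q$. For a rational lattice of covolume $1$, the Weil--Brezin (or Zak) transform turns sampling on $\Lambda$ into multiplication by a square matrix of theta functions, as in Zibulski--Zeevi \cite{ZZ}. When $\Lambda$ is complete, the determinant defines a periodic divisor $D\subset\C^n$. For a von Neumann lattice this is the usual theta divisor.

\begin{theorem}[= Theorem \ref{thm:rational}]
Let $\Lambda$ be a complete rational lattice of covolume $1$. Then $r_2(\Lambda)<\infty$ if and only if $D$ is a union of affine hyperplanes. In that case $r_2(\Lambda)\ge2^n$, and $\C^n/\Lambda$ is isogenous to a product of elliptic curves.
\end{theorem}

For $n=1$ it is well known that removal is controlled by the zero of the Zak transform \cite{BGZ,DJ}. In general, a function with finitely many nonzero samples produces a trigonometric relation along $D$. We separate its holomorphic and antiholomorphic variables to obtain a linear relation among exponentials on each component of $D$. The monodromy of the component then forces it to be a hyperplane.

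These results leave one class of complete lattices undecided. For a non-rational lattice of covolume $1$ we obtain only $r_2(\Lambda)\ge n+1$, because any $n$ points lie on a hyperplane. We do not know whether $r_2(\Lambda)$ can be finite for such a lattice.

\subsection{The critical exponents}
\quad\par

Both thresholds in Theorem \ref{thm:main} come from the theta divisor. The drop at $p=2$ reflects Koll\'ar's theorem that this divisor is log canonical \cite{Kol}. The exponent $2m/(m-1)$ is the summability threshold for Fourier coefficients of distributions carried by the theta divisor of the largest factor. One inequality follows from the mollification argument of Agranovsky--Narayanan \cite{AN}, and the other from stationary phase and the dominance of the Gauss map.

\subsection{Organization of the paper}
\quad\par

Section \ref{sec:prelim} collects the facts we need about Fock spaces and theta functions. Section \ref{sec:hyperplane} treats arbitrary lattices, and Section \ref{sec:rational} treats rational ones. In Section \ref{sec:main} we prove Theorem \ref{thm:main} and give examples. Appendix \ref{app} contains the lemma on Fourier coefficients.

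\subsection{Setup and notations}
\quad\par

All lattices have full rank, and all fundamental domains are bounded and measurable. We use the following notations.
\begin{itemize}
\item $a\cdot b=\sum a_jb_j$ and $e_a(x)=e^{2\pi i\omega(a,x)}=e^{\pi(a\cdot\bar x-\bar a\cdot x)}$. Orthogonality in $\C^n$ refers to the Hermitian form $a\cdot\bar b$.
\item $\langle f,g\rangle=\int_{\C^n}f^\flat\overline{g^\flat}$ whenever the integral converges absolutely.
\item $\Lambda^\circ=\{x:\omega(x,\Lambda)\subset\Z\}$. The functions $e_\lambda$, $\lambda\in\Lambda$, are the characters of $\C^n/\Lambda^\circ$. A von Neumann lattice satisfies $\Lambda^\circ=\Lambda$.
\item $\delta_\lambda$, $\lambda\in\Lambda$, is the standard basis of $\ell^2(\Lambda)$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

The material in this section is standard. We include the short proofs which fix our normalizations.

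\subsection{Fock spaces and Weyl operators}
\quad\par

The \emph{Weyl operators} $W_af(z)=k_a(z)f(z-a)$ are isometries of every $\F^p$, and
\begin{equation}\label{eq:weyl}
(W_af)^\flat(z)=e^{\pi i\omega(z,a)}f^\flat(z-a),\qquad W_aW_b=e^{-\pi i\omega(a,b)}W_{a+b}.
\end{equation}
For $p<\infty$, the sub-mean value inequality applied to $W_{-a}f$ gives
$$|f^\flat(a)|^p\le C\int_{|z-a|<1}|f^\flat|^p.$$
Hence $\F^p\subset\F^q$ for $p\le q$, and restriction of $f^\flat$ to a coset of a lattice is continuous from $\F^p$ to $\ell^p$. The same inequality in some of the variables shows that freezing those variables in $f\in\F^p$ gives an element of $\F^p$ in the others. The formula $\langle f,k_a\rangle=f^\flat(a)$ holds for all $f\in\F^\infty$, and the coherent states span a dense subspace of $\F^p$ for $1\le p<\infty$; see \cite{JPR}.

\subsection{Intertwiners and their trace}
\quad\par

Let $\Lambda$ be any lattice. For $\mu\in\Lambda$, define a unitary operator on $\ell^2(\Lambda)$ by
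$$(V_\mu c)(\lambda)=e^{\pi i\omega(\lambda,\mu)}c(\lambda-\mu).$$
Then $V_\mu^*=V_{-\mu}$ and $V_\mu\delta_0=\delta_\mu$. A bounded operator between any two of the spaces $\F^2$ and $\ell^2(\Lambda)$ is an \emph{intertwiner} if it commutes with the action of $\Lambda$ by $W_\mu$ and $V_\mu$. Intertwiners are stable under products, adjoints, functional calculus and polar decomposition. By \eqref{eq:weyl}, the \emph{sampling operator}
$$\Phi:\F^2\to\ell^2(\Lambda),\qquad \Phi f=f^\flat|_\Lambda,$$
is an intertwiner. It is injective exactly when $\Lambda$ is complete. For an operator $X$ on $\ell^2(\Lambda)$, put $\tr X=\langle X\delta_0,\delta_0\rangle$.

The next lemma is the averaging argument behind the density theorem; see \cite{Bek,RV}.

\begin{lemma}\label{lem:trace}
If $X_1,X_2$ are intertwiners of $\ell^2(\Lambda)$, then $\tr(X_1X_2)=\tr(X_2X_1)$. If $K:\F^2\to\ell^2(\Lambda)$ is an intertwiner and $Q$ is a fundamental domain of $\Lambda$, then
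$$\int_Q\|Kk_a\|^2\,da=\tr(KK^*).$$
\end{lemma}
\begin{proof}
An intertwiner $X$ satisfies $\langle X\delta_0,\delta_\lambda\rangle=\langle X\delta_{-\lambda},\delta_0\rangle$. Hence $\tr(X^*X)=\tr(XX^*)$, and the first claim follows by polarization. For the second, let $g=K^*\delta_0$. Then $|(Kk_a)(\lambda)|=|\langle k_a,W_\lambda g\rangle|=|g^\flat(a-\lambda)|$, so the integral equals $\|g\|^2$.
\end{proof}

\subsection{Theta functions and the Weil--Brezin transform}\label{sub:theta}
\quad\par

Let $\Gamma$ be a von Neumann lattice. Choose $\chi:\Gamma\to\{\pm1\}$ with $\chi(\gamma+\gamma')=(-1)^{\omega(\gamma,\gamma')}\chi(\gamma)\chi(\gamma')$. Then $U_\gamma=\chi(\gamma)W_\gamma$ is a representation of $\Gamma$. The entire functions fixed by all $U_\gamma$ are the canonical theta functions of a principal polarization, so they form a line \cite[\S3.2]{BL}. Let $\theta$ span this line. The function $|\theta^\flat|$ is $\Gamma$-periodic, and we normalize it by $\int_Q|\theta^\flat|^2=1$, where $Q$ is a fundamental domain of $\Gamma$. Put
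$$\Theta=\{\theta=0\}\subset\C^n,\qquad \theta_x=W_{-x}\theta\in\F^\infty.$$
By \eqref{eq:weyl}, $\theta_x$ spans the space of entire functions $g$ satisfying $U_\gamma g=e_\gamma(x)g$ for all $\gamma$. Moreover $\theta_x^\flat(0)=\theta^\flat(x)$, and $\theta_x$ vanishes on $\Gamma$ when $x\in\Theta$.

For $f\in\F^1$, the \emph{Weil--Brezin transform} is $Zf(x)=\langle f,\theta_x\rangle$. It satisfies $Z(U_\gamma f)=e_\gamma Zf$.

\begin{proposition}\label{prop:WB}
For $f\in\F^1$ and $a,x\in\C^n$,
\begin{equation}\label{eq:WB}
\sum_{\gamma\in\Gamma}\langle f,U_\gamma k_a\rangle e_\gamma(x)=Zf(x)\,\theta_x^\flat(a).
\end{equation}
For every fundamental domain $Q$, the map $Z$ extends to a unitary operator $\F^2\to L^2(Q)$, with inverse $u\mapsto\int_Qu(x)\theta_x\,dx$.
\end{proposition}
\begin{proof}
The entire function $g=\sum_\gamma e_{-\gamma}(x)U_\gamma f$ satisfies $U_\gamma g=e_\gamma(x)g$, so it is a multiple of $\theta_x$. Unfolding $\int_Qg^\flat\overline{\theta_x^\flat}$ shows that the multiple is $Zf(x)$. Evaluation at $a$ gives \eqref{eq:WB}. Integrating over $x\in Q$ gives $f=\int_QZf(x)\theta_x\,dx$, and pairing this with $f$ shows that $Z$ is isometric. Its range contains the functions $Z(U_\gamma k_0)=e_\gamma\overline{\theta^\flat}$. These span a dense subspace of $L^2(Q)$, because $\theta^\flat$ is bounded and nonzero almost everywhere.
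\end{proof}

We use three results on abelian varieties.
\begin{itemize}
\item[(A1)] There is a unique orthogonal decomposition $\C^n=\bigoplus H_j$, $\Gamma=\bigoplus(\Gamma\cap H_j)$, into complex subspaces for which the principally polarized factors are indecomposable. The theta divisor of each factor is reduced and irreducible \cite[\S4.3]{BL}. We choose $\chi$ to be a product, so that $\theta$ is the product of the theta functions of the factors.
\item[(A2)] The Gauss map of an irreducible theta divisor, from its smooth locus to the projective space of hyperplanes, is dominant \cite[\S4.4]{BL}.
\item[(A3)] The function $|\theta|^{-q}$ is locally integrable for every $0<q<2$ \cite[Theorem 17.13]{Kol}.
\end{itemize}

\section{Removing a hyperplane from an arbitrary lattice}\label{sec:hyperplane}

The goal of this section is the following theorem.

\begin{theorem}\label{thm:hyperplane}
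Let $\Lambda\subset\C^n$ be a complete lattice.
\begin{enumerate}
\item For every complex affine hyperplane $\Pi$, the set $\Lambda\setminus\Pi$ is complete.
\item If $n\ge2$ and $S$ is finite, the system $\{k_\lambda\}_{\lambda\in\Lambda\setminus S}$ is not minimal.
\item If $\covol(\Lambda)\ne1$, then $r_2(\Lambda)=\infty$.
\end{enumerate}
\end{theorem}

Subsection \ref{sub:derivation} attaches a derivation to the hyperplane, and Subsection \ref{sub:energy} uses it to prove the energy bound. The theorem is deduced in Subsection \ref{sub:proofA}.

\subsection{The derivation attached to a hyperplane}\label{sub:derivation}
\quad\par

After a unitary change of coordinates, $\Pi$ is the zero set of $h(z)=z_1-b$. Let $T$ denote multiplication by $h$, with its maximal domain, on either $\F^2$ or $\ell^2(\Lambda)$. In both cases $T$ is closed and densely defined.

\begin{definition}
A bounded operator $X$ between two of these spaces is \emph{differentiable} if it maps $\Dom T$ into $\Dom T$ and $\nabla X:=TX-XT$ extends to a bounded operator.
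\end{definition}

Products of differentiable operators are differentiable, and the Leibniz rule holds. If $X$ is differentiable, positive and invertible, then $X^{-1}$ is differentiable, with $\nabla(X^{-1})=-X^{-1}(\nabla X)X^{-1}$. Indeed, write $X^{-1}=\|X\|^{-1}\sum_jN^j$ with $N=1-X/\|X\|$. Then $\|N\|<1$ and $\|\nabla(N^j)\|\le j\|N\|^{j-1}\|\nabla N\|$, so the claim follows because $T$ is closed.

Define
$$(\Phi_1f)(\lambda)=\langle f,W_\lambda z_1\rangle=\frac1\pi\,\frac{\partial(W_{-\lambda}f)}{\partial z_1}(0).$$
Cauchy's estimate shows that $\Phi_1:\F^2\to\ell^2(\Lambda)$ is bounded. It is an intertwiner by \eqref{eq:weyl}.

\begin{lemma}\label{lem:derivatives}
The operators $\Phi$, $\Phi^*$ and $\Phi_1$ are differentiable, and
$$\nabla\Phi=0,\qquad\nabla(\Phi^*)=\Phi_1^*,\qquad\nabla\Phi_1=-\tfrac1\pi\Phi.$$
Moreover, $\tr(\nabla X)=0$ for every differentiable operator $X$ on $\ell^2(\Lambda)$.
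\end{lemma}
\begin{proof}
The first identity says that $\Phi(hf)=h\Phi f$. The second holds on each $\delta_\lambda$, since $hk_\lambda=h(\lambda)k_\lambda+W_\lambda z_1$. It extends to $\Dom T$ because finitely supported sequences form a core and $T$ is closed. For the third, differentiate
$$W_{-\lambda}(hf)=(z_1+h(\lambda))\,W_{-\lambda}f$$
at the origin to get $\Phi_1(hf)=h\Phi_1f+\frac1\pi\Phi f$. Finally, $(\nabla X)\delta_0=(h-h(0))X\delta_0$ vanishes at $0$.
\end{proof}

\subsection{The energy bound}\label{sub:energy}
\quad\par

For $\eps>0$ put
$$R=(\Phi^*\Phi+\eps)^{-1},\qquad \widetilde R=(\Phi\Phi^*+\eps)^{-1},\qquad\Psi_\eps=R\Phi^*.$$
Then $\Psi_\eps\Phi=1-\eps R$ and $\Phi\Psi_\eps=1-\eps\widetilde R$. By Lemma \ref{lem:derivatives}, $\Psi_\eps$ is differentiable and
\begin{equation}\label{eq:dPsi}
\nabla\Psi_\eps=R\Phi_1^*-R\Phi_1^*\Phi R\Phi^*=\eps R\Phi_1^*\widetilde R.
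\end{equation}
Set $B_\eps=(\nabla\Psi_\eps)\Phi$, and fix a fundamental parallelepiped $Q$ of $\Lambda$.

\begin{proposition}\label{prop:energy}
For all $f\in\F^2$ and $\eps>0$,
\begin{equation}\label{eq:energy}
\int_Q|(B_\eps f)^\flat|^2\le\frac1\pi\|f\|^2.
\end{equation}
If $\Lambda$ is complete, then $(B_\eps f)^\flat\to0$ in $L^2(Q)$ as $\eps\to0$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:derivatives} and \eqref{eq:dPsi}, the identity $\tr\nabla(\Phi_1\Psi_\eps)=0$ reads
$$\eps\tr(\Phi_1R\Phi_1^*\widetilde R)=\tfrac1\pi\tr(1-\eps\widetilde R).$$
The right side is at most $1/\pi$. Consider the intertwiner $K=\eps\widetilde R^{1/2}\Phi_1R$. Since $\eps R^2\le R$, Lemma \ref{lem:trace} gives
$$\int_Q\|Kk_a\|^2\,da=\tr(KK^*)\le\eps\tr(\widetilde R^{1/2}\Phi_1R\Phi_1^*\widetilde R^{1/2})\le\frac1\pi.$$
Now $B_\eps=K^*\widetilde R^{1/2}\Phi$ and $\|\widetilde R^{1/2}\Phi\|\le1$. Therefore $|(B_\eps f)^\flat(a)|\le\|f\|\,\|Kk_a\|$, which proves \eqref{eq:energy}.

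Suppose $\Lambda$ is complete. Then $\Phi^*\Phi$ is injective, so $\eps R\to0$ strongly by the spectral theorem. Since $\nabla\Phi=0$, we have $B_\eps=\nabla(1-\eps R)$. Hence for $f\in\Dom T$,
$$B_\eps f=\eps R(hf)-h\cdot\eps Rf,$$
and this tends to zero uniformly on $Q$. As $\Dom T$ is dense, the uniform bound \eqref{eq:energy} gives the convergence for every $f$.
\end{proof}

\subsection{Proof of the hyperplane theorem}\label{sub:proofA}
\quad\par

Part (3) needs one more lemma. Its proof is the F{\o}lner counting argument used for zero divisors in amenable group algebras (cf.\ \cite{Ele}).

\begin{lemma}\label{lem:folner}
If the range of $\Phi$ contains a nonzero finitely supported sequence $c$, then it is dense in $\ell^2(\Lambda)$.
\end{lemma}
\begin{proof}
Identify $\Lambda$ with $\Z^{2n}$ and let $\Lambda_N=\Z^{2n}\cap[-N,N]^{2n}$. Choose $N_0$ with $\operatorname{supp}c\subset\Lambda_{N_0}$. The sequences $V_\mu c$, $\mu\in\Lambda_N$, lie in the range of $\Phi$ and are supported in $\Lambda_{N+N_0}$. They are linearly independent, since the lexicographically largest points of their supports are distinct.

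Let $P$ be the projection onto the orthogonal complement of the range. It is an intertwiner, so all its diagonal entries equal $\tr P$. Its compression to $\ell^2(\Lambda_{N+N_0})$ is a positive contraction whose kernel has dimension at least $|\Lambda_N|$. Hence
$$|\Lambda_{N+N_0}|\tr P\le|\Lambda_{N+N_0}|-|\Lambda_N|.$$
Letting $N\to\infty$ gives $\tr P=0$, and so $P=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hyperplane}]
(1) Let $f\in\F^2$ vanish on $\Lambda\setminus\Pi$. Then $\Phi f\in\Dom T$ and $T\Phi f=0$, so
$$h\cdot(f-\eps Rf)=T\Psi_\eps\Phi f=(\nabla\Psi_\eps)\Phi f=B_\eps f.$$
As $\eps\to0$, the left side tends to $hf$ uniformly on $Q$. By Proposition \ref{prop:energy}, $hf=0$ almost everywhere on $Q$. Hence $f=0$.

(2) Suppose the system is minimal. For each $\lambda\in\Lambda\setminus S$ there is then $f_\lambda\in\F^2$ which is nonzero at $\lambda$ and vanishes on the rest of $\Lambda\setminus S$. Since $n\ge2$, some hyperplane $\Pi$ contains infinitely many lattice points. Choose $|S|+1$ of them outside $S$. A nontrivial linear combination of the corresponding $f_\lambda$ vanishes on $S$. It is nonzero and vanishes on $\Lambda\setminus\Pi$, contradicting (1).

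(3) Suppose $r_2(\Lambda)<\infty$. Since $\Phi$ is injective, its range contains a nonzero finitely supported sequence, so the range is dense by Lemma \ref{lem:folner}. The polar part $J$ of $\Phi$ is therefore a unitary intertwiner. By Lemma \ref{lem:trace},
\[\covol(\Lambda)=\int_Q\|Jk_a\|^2\,da=\tr(JJ^*)=1.\qedhere\]
\end{proof}

\section{The theta divisor of a rational lattice}\label{sec:rational}

Throughout this section, $\Lambda$ is a rational lattice of covolume $1$. We construct the divisor $D$ and state the criterion in Subsection \ref{sub:divisor}. Subsection \ref{sub:exp} contains the monodromy argument, and the criterion is proved in Subsection \ref{sub:proofB}.

\subsection{Construction of the divisor}\label{sub:divisor}
\quad\par

A symplectic basis of $\Lambda\otimes\Q$ spans a von Neumann lattice $\Gamma$ commensurable with $\Lambda$. We use the notation of Subsection \ref{sub:theta} for $\Gamma$, and put $\Lambda_0=\Lambda\cap\Gamma$. Since both lattices have covolume $1$,
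$$d:=[\Lambda:\Lambda_0]=[\Gamma:\Lambda_0]=[\Lambda_0^\circ:\Gamma].$$
Choose representatives $t_1,\dots,t_d$ of $\Lambda/\Lambda_0$ and $s_1,\dots,s_d$ of $\Lambda_0^\circ/\Gamma$, and let $\vartheta_l=\theta_{s_l}$. We express the Weil--Brezin transform in the family of theta bases $(W_{-x}\vartheta_l)_l$ (cf.\ \cite{BMN} and \cite[Section 4]{CLLSY}):
$$\mathbf Zf(x)=\big(\langle f,W_{-x}\vartheta_l\rangle\big)_{l=1}^d.$$
The $l$-th entry equals $Zf(x+s_l)$ up to a factor of modulus one. By Proposition \ref{prop:WB}, $\mathbf Z$ extends to a unitary operator $\F^2\to L^2(Q_0;\C^d)$ for any fundamental parallelepiped $Q_0$ of $\Lambda_0^\circ$, placed anywhere in $\C^n$. For $\nu\in\Lambda_0$ we have $\mathbf Z(U_\nu f)=e_\nu\mathbf Zf$. Consequently
\begin{equation}\label{eq:samples}
\langle f,U_\nu k_{t_j}\rangle=\int_{Q_0}(M\,\mathbf Zf)_j(x)\,e_{-\nu}(x)\,dx,
\end{equation}
where $M_{jl}(x)=(W_{-x}\vartheta_l)^\flat(t_j)$. Explicitly,
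\begin{equation}\label{eq:M}
M_{jl}(x)=e^{-\pi t_j\cdot\bar x-\pi|x|^2/2-\pi|t_j|^2/2}A_{jl}(x),\qquad A_{jl}(x)=\vartheta_l(x+t_j).
\end{equation}
The matrix $A$ is holomorphic. Translation by an element of $\Lambda_0^\circ$ permutes the columns of $M$ and multiplies them by factors of modulus one. Hence $|\det M|$ is $\Lambda_0^\circ$-periodic.

By \eqref{eq:samples}, the $\nu$-th Fourier coefficient of $(M\,\mathbf Zf)_j$ is a nonzero multiple of $f(t_j+\nu)$. It follows that $\Lambda$ is complete if and only if $\det A\not\equiv0$. Indeed, if $\det A\not\equiv0$ then $M$ is invertible almost everywhere. If $\det A\equiv0$, a measurable unit vector field in $\ker M$ is the transform of a nonzero function vanishing on $\Lambda$.

\begin{definition}
If $\Lambda$ is complete, its \emph{theta divisor} with respect to these choices is the $\Lambda_0^\circ$-periodic hypersurface $D=\{\det A=0\}\subset\C^n$.
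\end{definition}

For a von Neumann lattice we take $\Gamma=\Lambda$ and $t_1=s_1=0$. Then $A=\theta$, so $\Lambda$ is complete and $D=\Theta$.

\begin{theorem}\label{thm:rational}
Let $\Lambda$ be a complete rational lattice of covolume $1$. Then $r_2(\Lambda)<\infty$ if and only if every irreducible component of $D$ is an affine hyperplane. In that case $r_2(\Lambda)\ge2^n$, and $\C^n/\Lambda$ is isogenous to a product of elliptic curves.
\end{theorem}

\subsection{Exponentials on a periodic divisor}\label{sub:exp}
\quad\par

From now on $\Lambda$ is complete. Irreducible components are always taken in $\C^n$.

\begin{lemma}\label{lem:monodromy}
Let $Y$ be an irreducible component of $D$, and let $G$ be its stabilizer in $\Lambda_0^\circ$.
\begin{enumerate}
\item The quotient $Y/G$ is compact.
\item Let $S\subset\C^n$ be finite, and suppose that $\sum_{\lambda\in S}c_\lambda e^{\pi y\cdot\bar\lambda}=0$ for all $y\in Y$, with $c_{\lambda_0}\ne0$. Then $Y$ is an affine hyperplane orthogonal to $\lambda-\lambda_0$ for some $\lambda\in S\setminus\{\lambda_0\}$.
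\end{enumerate}
\end{lemma}
\begin{proof}
(1) The components of $D$ form a locally finite family. So only finitely many distinct translates $Y+\gamma_1,\dots,Y+\gamma_N$ of $Y$ by $\Lambda_0^\circ$ meet $\overline{Q_0}$. Given $y\in Y$, choose $\gamma\in\Lambda_0^\circ$ with $y+\gamma\in\overline{Q_0}$. Then $\gamma-\gamma_j\in G$ for some $j$. Thus every $G$-orbit in $Y$ meets the compact set $Y\cap\bigcup_j(\overline{Q_0}-\gamma_j)$.

(2) Each $e^{\pi y\cdot\bar\lambda}$ is a nonzero joint eigenvector for the action of $G$ on functions on $Y$. The sum of the joint eigenspaces is direct. Hence some $\lambda\in S\setminus\{\lambda_0\}$ gives the same character of $G$ as $\lambda_0$. The holomorphic function $\exp(\pi y\cdot\overline{(\lambda-\lambda_0)})$ is then $G$-invariant on $Y$. By (1) its modulus attains a maximum on $Y$, so it is constant there. As $Y$ is connected, $y\cdot\overline{(\lambda-\lambda_0)}$ is constant on $Y$. Since $\dim Y=n-1$, the set $Y$ is the whole hyperplane.
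\end{proof}

\begin{proposition}\label{prop:neighbours}
Let $f\in\F^2$, and suppose that $S=\{\lambda\in\Lambda:f(\lambda)\ne0\}$ is finite and nonempty. Then for every component $Y$ of $D$ and every $\lambda_0\in S$, there is $\lambda\in S\setminus\{\lambda_0\}$ such that $Y$ is an affine hyperplane orthogonal to $\lambda-\lambda_0$.
\end{proposition}
\begin{proof}
\textbf{Step 1.} Choose a smooth point of $Y$ near which $A|_Y$ has constant rank. Take holomorphic coordinates $(u,v)\in\C^{n-1}\times\C$ on a small polydisc $O$ about it, with $Y\cap O=\{v=0\}$. Place $Q_0$ so that it contains $O$. The rank is less than $d$, so after shrinking $O$ there is a nowhere zero holomorphic row vector $b(u)$ with $b(u)A(u,0)=0$. We regard $b$ as a function on $O$. Then $|bA|\le C|v|$.

Fix $j_0$ with $b_{j_0}\not\equiv0$. Replacing $f$ by $W_\mu f$ with $\mu\in\Lambda$ translates $S$ by $\mu$ and does not change the assertion. So we may assume that $\lambda_0=t_{j_0}$.

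\textbf{Step 2.} Write each $\lambda\in S$ as $t_{j(\lambda)}+\nu(\lambda)$ with $\nu(\lambda)\in\Lambda_0$. By \eqref{eq:samples}, $(M\,\mathbf Zf)_j$ is a linear combination, with nonzero coefficients, of the $e_{\nu(\lambda)}$ for which $j(\lambda)=j$. Using \eqref{eq:M}, we obtain almost everywhere on $O$
$$e^{-\pi|x|^2/2}\,b(x)A(x)\,\mathbf Zf(x)=\sum_{\lambda\in S}\beta_\lambda(x)e^{\pi\lambda\cdot\bar x}=:g(x),$$
where
$$\beta_\lambda(x)=c_\lambda\,b_{j(\lambda)}(x)\,e^{-\pi\overline{\nu(\lambda)}\cdot x},\qquad c_\lambda\ne0.$$
Thus $|g|\le C|v|\,|\mathbf Zf|$, and so $g/v\in L^2(O)$. The function $g$ is continuous, while $|v|^{-2}$ is not integrable near any point of $Y\cap O$. Therefore $g=0$ on $Y\cap O$.

\textbf{Step 3.} On $(Y\cap O)\times(Y\cap O)$, the function $\sum_\lambda\beta_\lambda(x)e^{\pi\lambda\cdot\bar y}$ is holomorphic in $x$ and antiholomorphic in $y$. It vanishes on the diagonal, hence identically. Fix $x\in Y\cap O$ with $\beta_{\lambda_0}(x)\ne0$ and take complex conjugates. This gives
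$$\sum_{\lambda\in S}\overline{\beta_\lambda(x)}\,e^{\pi y\cdot\bar\lambda}=0$$
for $y\in Y\cap O$, and hence on all of the irreducible set $Y$. Now apply Lemma \ref{lem:monodromy}(2).
\end{proof}

\subsection{Proof of the criterion}\label{sub:proofB}
\quad\par

Call a real subspace of $\C^n$ \emph{rational} if it is spanned by vectors of $\Lambda\otimes\Q$.

\begin{lemma}\label{lem:normals}
Suppose that every component of $D$ is an affine hyperplane. Then their normal lines are rational and span $\C^n$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:monodromy}(1), the direction of each component is a rational subspace. Its normal line is its annihilator under $\omega$, so it is rational too.

Let $H$ be the intersection of the directions, with $H=\C^n$ if $D$ is empty. This is a rational complex subspace. Choose $x_0\notin D$. Then $x_0+H$ misses $D$, and $\log|\det M|$ is continuous on $x_0+H$ and periodic under a lattice of $H$. So it attains a minimum there. By \eqref{eq:M} it is the sum of a pluriharmonic function and $-\pi d|x|^2/2$. Such a function has no minimum unless $H=0$.
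\end{proof}

\begin{lemma}\label{lem:count}
Let $L_1,\dots,L_n$ be complex lines spanning $\C^n$, and let $S$ be a finite nonempty set. If $|S\cap(\lambda+L_j)|\ge\kappa$ for all $\lambda\in S$ and all $j$, then $|S|\ge\kappa^n$.
\end{lemma}
\begin{proof}
The set $S$ meets at least $\kappa$ cosets of $L_1+\dots+L_{n-1}$. By induction on $n$, each of them contains at least $\kappa^{n-1}$ points of $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rational}]
Suppose that a nonzero $f\in\F^2$ vanishes at all but finitely many points of $\Lambda$. By completeness, $S=\{\lambda\in\Lambda:f(\lambda)\ne0\}$ is nonempty. By Proposition \ref{prop:neighbours}, all components of $D$ are hyperplanes. Lemma \ref{lem:normals} provides rational normal lines $L_1,\dots,L_n$ spanning $\C^n$, and
$$\prod_jL_j/(\Lambda\cap L_j)\longrightarrow\C^n/\Lambda$$
is an isogeny. Proposition \ref{prop:neighbours} also shows that Lemma \ref{lem:count} applies with $\kappa=2$. Hence $|S|\ge2^n$.

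Conversely, suppose that all components are hyperplanes. Let $Y_1,\dots,Y_N$ represent them modulo $\Lambda_0^\circ$, and let $\kappa$ be the largest order of vanishing of $\det A$ along a component. By Lemma \ref{lem:normals} there are nonzero vectors $\nu_j\in\Lambda_0$ normal to $Y_j$. The character $e_{\nu_j}$ takes a constant value $\zeta_j$ on $Y_j+\Lambda_0^\circ$. Put
$$q=\prod_{j=1}^N(e_{\nu_j}-\zeta_j)^\kappa.$$
Near any point, $\det A$ is a unit times a product of powers of the affine equations of the components through that point. At most one translate of each $Y_j$ occurs among them. Hence $|q|\le C|\det M|$ on $\overline{Q_0}$, and $qM^{-1}$ is bounded there. Let $f\in\F^2$ be the function for which $\mathbf Zf$ is the first column of $qM^{-1}$. Then $M\,\mathbf Zf=(q,0,\dots,0)^T$. By \eqref{eq:samples}, $f$ is nonzero and vanishes at all but finitely many points of $\Lambda$.
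\end{proof}

\section{The removal theorem}\label{sec:main}

In this section we prove Theorem \ref{thm:main}. Throughout, $\Gamma=\Lambda$ is a von Neumann lattice, $m=m(\Gamma)$, and we use the notation of Subsection \ref{sub:theta}. We first prove uniqueness below the critical exponent, and then construct the functions which give the upper bounds for $r_p$.

\subsection{Uniqueness up to the critical exponent}
\quad\par

\begin{lemma}\label{lem:unique}
If $p<\infty$ and $(m-1)p\le2m$, then $\Gamma$ is a uniqueness set for $\F^p$.
\end{lemma}
\begin{proof}
We may assume $p\ge2$. A product of uniqueness sets is a uniqueness set, as one sees by freezing one group of variables at a time. By (A1), it is therefore enough to prove the lemma under the assumption $(n-1)p\le2n$.

For $f\in\F^p$ and $a\in\C^n$, consider the $\Gamma$-periodic distribution
$$u_a=\sum_{\gamma\in\Gamma}\langle f,U_\gamma k_a\rangle e_\gamma.$$
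Its coefficients have modulus $|f^\flat(a+\gamma)|$. So they lie in $\ell^p$ and depend continuously on $f$. By \eqref{eq:WB}, the identity
$$\theta^\flat(x)\,u_a(x)=\theta_x^\flat(a)\,u_0(x)$$
holds for $f\in\F^1$. By density it holds, as an identity of distributions in $x$, for all $f\in\F^p$.

If $f$ vanishes on $\Gamma$, then $u_0=0$, so $u_a$ is supported in $\Theta$. Lemma \ref{lem:thin} gives $u_a=0$. In particular $f(a)=0$ for every $a$.
\end{proof}

\subsection{Functions with few nonzero samples}
\quad\par

\begin{lemma}\label{lem:one}
For every $p>2$ there is $f\in\F^p$ with $f(0)=1$ which vanishes on $\Gamma\setminus\{0\}$.
\end{lemma}
\begin{proof}
The map $u\mapsto(\int_Qu(x)\theta_x\,dx)^\flat$ is bounded from $L^1(Q)$ to $L^\infty(\C^n)$. It is bounded from $L^2(Q)$ to $L^2(\C^n)$ by Proposition \ref{prop:WB}. By the Riesz--Thorin theorem it maps $L^q(Q)$ to $L^p(\C^n)$, where $1/p+1/q=1$. Since $q<2$, (A3) allows us to take $u=1/\theta^\flat$. The resulting $f\in\F^p$ satisfies
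$$\langle f,U_\gamma k_0\rangle=\int_Qu(x)\,\theta^\flat(x)\,e_{-\gamma}(x)\,dx=\int_Qe_{-\gamma},$$
which is $1$ for $\gamma=0$ and $0$ otherwise.
\end{proof}

\begin{lemma}\label{lem:zero}
If $p<\infty$ and $(m-1)p>2m$, then some nonzero $f\in\F^p$ vanishes on $\Gamma$.
\end{lemma}
\begin{proof}
A function of the variables of one factor can be regarded as a function on $\C^n$. So we may assume that $\Gamma$ is indecomposable and $n=m\ge2$. By (A2), the Gauss map is a local biholomorphism at some smooth point $x_0\in\Theta$. After a unitary change of coordinates, $\Theta$ is parametrized near $x_0$ by
$$x(u)=x_0+(u,g(u)),\qquad u\in\C^{n-1},$$
where $g$ is holomorphic near $0$, $g(0)=0$, and the complex Hessian $g''$ is invertible. Let $\psi$ be a smooth cutoff with $\psi(0)=1$, supported where $g''$ is invertible and $u\mapsto x(u)$ is injective modulo $\Gamma$. Put
$$f=\int\psi(u)\,\theta_{x(u)}\,du\in\F^\infty.$$
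This function vanishes on $\Gamma$, because each $\theta_{x(u)}$ does. Moreover,
\begin{equation}\label{eq:osc}
\langle f,U_\gamma k_a\rangle=\int\psi(u)\,\theta_{x(u)}^\flat(a)\,e_{-\gamma}(x(u))\,du.
\end{equation}
These numbers are the Fourier coefficients of a measure on $\C^n/\Gamma$, and this measure is nonzero when $\theta(a+x_0)\ne0$. Hence $f\ne0$.

Write $\gamma=|\gamma|\eta$ with $\eta=(\eta',\eta_n)$ a unit vector. Up to a constant, the phase in \eqref{eq:osc} is $2\pi|\gamma|\,\varphi_\eta(u)$, where
$$\varphi_\eta(u)=\operatorname{Im}\big(\bar\eta'\cdot u+\bar\eta_n\,g(u)\big).$$
If $\eta_n=0$, then $\varphi_\eta$ has no critical points. If $\eta_n\ne0$, its real Hessian is nondegenerate, being the imaginary part of the nondegenerate complex form $\bar\eta_ng''$. The integral is over $2n-2$ real variables, and $(\eta,a)$ ranges over a compact set when $a\in\overline Q$. Stationary phase with parameters \cite[Theorems 7.7.1 and 7.7.6]{Hor} therefore gives
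$$|f^\flat(a+\gamma)|\le C(1+|\gamma|)^{-(n-1)},\qquad a\in\overline Q,\ \gamma\in\Gamma.$$
Since $(n-1)p>2n$, we conclude that $f\in\F^p$.
\end{proof}

The last ingredient is the one-variable computation of Perelomov \cite{Per71}; see also \cite{Zhu}.

\begin{lemma}\label{lem:n=1}
If $n=1$ and $p<\infty$, then $r_p(\Gamma)=\lfloor2/p\rfloor+1$.
\end{lemma}
\begin{proof}
Let $\sigma=\theta_x$ with $x\in\Theta$. It has simple zeros exactly on $\Gamma$, and $|\sigma^\flat|$ is periodic. For a finite set $S\subset\Gamma$ put $q_S=\prod_{\gamma\in S}(z-\gamma)$. Suppose $f\in\F^p$ vanishes on $\Gamma\setminus S$. Then $q=fq_S/\sigma$ is entire. It has polynomial growth outside small discs about the lattice points, hence everywhere by the maximum principle. So $q$ is a polynomial. On the other hand, for a nonzero polynomial $q$, the function $\sigma q/q_S$ lies in $\F^p$ if and only if $p(|S|-\deg q)>2$. Thus a nonzero $f$ exists exactly when $|S|>2/p$.
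\end{proof}

\subsection{Proof of the removal theorem}
\quad\par

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $x\in\Theta$, the function $\theta_x\in\F^\infty$ vanishes on $\Gamma$, so $r_\infty(\Gamma)=0$. Now let $p<\infty$. If $(m-1)p>2m$, then $r_p(\Gamma)=0$ by Lemma \ref{lem:zero}. If $p>2$ and $(m-1)p\le2m$, then $r_p(\Gamma)=1$ by Lemmas \ref{lem:unique} and \ref{lem:one}.

Suppose $p\le2$ and $m\ge2$. By (A1) and (A2), the Gauss map of $\Theta$ is not locally constant, so $\Theta$ is not a union of hyperplanes. Theorem \ref{thm:rational} gives $r_2(\Gamma)=\infty$. Since $\F^p\subset\F^2$, also $r_p(\Gamma)=\infty$.

Finally, suppose $p\le2$ and $m=1$, and let $\kappa=\lfloor2/p\rfloor+1$. In suitable unitary coordinates $\Gamma=\Gamma_1\times\dots\times\Gamma_n$, where each $\Gamma_j\subset\C$ is a von Neumann lattice. A product of the one-variable functions from Lemma \ref{lem:n=1} shows that $r_p(\Gamma)\le\kappa^n$. Conversely, let $f\in\F^p$ be nonzero, with $S=\{\gamma\in\Gamma:f(\gamma)\ne0\}$ finite. This set is nonempty by Lemma \ref{lem:unique}. By Lemma \ref{lem:n=1}, each coordinate line through a point of $S$ contains at least $\kappa$ points of $S$. Lemma \ref{lem:count} gives $|S|\ge\kappa^n$.
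\end{proof}

\subsection{Examples}
\quad\par

\subsubsection{The standard lattice}
For $\Lambda=\Z[i]^n$, removing the $2^n$ points $\{0,1\}^n$ destroys completeness, and removing fewer points never does. These points lie on two parallel hyperplanes. So Theorem \ref{thm:hyperplane}(1) does not extend to two hyperplanes.

\subsubsection{A hexagonal Gaussian}
Let $B=\left(\begin{smallmatrix}2&1\\1&2\end{smallmatrix}\right)$ and $\Lambda=B^{1/2}\Z^2+iB^{-1/2}\Z^2$. This is a von Neumann lattice, and rotation of $\R^2$ by $2\pi/3$ induces a polarized automorphism of order three. If $m(\Lambda)$ were $1$, this automorphism would preserve both elliptic factors, and one of them would have complex multiplication by $\Q(\sqrt{-3})$. This is impossible, since $\C^2/\Lambda$ is isogenous to $(\C/\Z[i])^2$. Hence $m(\Lambda)=2$, and $r_p(\Lambda)$ equals $\infty$ for $p\le2$, equals $1$ for $2<p\le4$, and equals $0$ for $p>4$.

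By the Bargmann transform and a linear change of variables, the integer time-frequency shifts of $e^{-2\pi(x^2+xy+y^2)}$ stay complete in $L^2(\R^2)$ after any finite removal. Those of $e^{-\pi(x^2+y^2)}$ lose completeness when four suitable ones are removed.

\subsubsection{A rational lattice which is not integral}
Let $\Lambda=\{(\alpha,\beta+\alpha/2):\alpha,\beta\in\Z[i]\}$. It is rational of covolume $1$, but is not a von Neumann lattice. It is complete, as one sees by restricting first to the lines $\{\alpha\}\times\C$. Choose one-variable functions $f_1,f_2\in\F^2$ whose samples on $\Z[i]$ are supported on $\{0,2\}$ and $\{0,1\}$ respectively. Then $f_1(z_1)f_2(z_2)$ has four nonzero samples on $\Lambda$. By Theorem \ref{thm:rational}, $r_2(\Lambda)=4$.

\appendix

\section{Distributions supported on a divisor}\label{app}

The following is a periodic version of a theorem of Agranovsky--Narayanan \cite{AN}. We give the proof because the divisor may be singular.

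\begin{lemma}\label{lem:thin}
Let $\Gamma\subset\C^n$ be a von Neumann lattice, and let $2\le p<\infty$ satisfy $(n-1)p\le2n$. If $c\in\ell^p(\Gamma)$ and the distribution $u=\sum_\gamma c_\gamma e_\gamma$ is supported in $\Theta$, then $u=0$.
\end{lemma}
\begin{proof}
We work on $\C^n/\Gamma$, where the image of $\Theta$ has finite area. By Lelong's inequality \cite[\S15]{Chi}, a ball of small radius $\eps$ centred on $\Theta$ contains area at least a fixed multiple of $\eps^{2n-2}$. Hence an $\eps$-separated subset of the divisor has $O(\eps^{2-2n})$ points, and its $\eps$-neighbourhood has volume $O(\eps^2)$.

Let $\phi$ be smooth, supported in the unit ball, with integral $1$. Put $\hat\phi(a)=\int\phi\,e_{-a}$, and let $u_\eps$ be the convolution of $u$ with $\eps^{-2n}\phi(\cdot/\eps)$. It is supported in the $\eps$-neighbourhood of $\Theta$. The Cauchy--Schwarz inequality and Parseval's identity give
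$$\|u_\eps\|_{L^1}^2\le C\eps^2\sum_\gamma|c_\gamma|^2|\hat\phi(\eps\gamma)|^2.$$
For fixed $N$, the terms with $|\gamma|\le N$ contribute $O(\eps^2)$. By H\"older's inequality and the rapid decay of $\hat\phi$, the other terms contribute at most
$$C\eps^{2-2n(1-2/p)}\Big(\sum_{|\gamma|>N}|c_\gamma|^p\Big)^{2/p},$$
with $C$ independent of $N$ and $\eps$. The exponent of $\eps$ is nonnegative by assumption. Letting $\eps\to0$ and then $N\to\infty$ shows that $\|u_\eps\|_{L^1}\to0$. Since $u_\eps\to u$ as distributions, $u=0$.
\end{proof}

\end{document}
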